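\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\epsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}

\title{Loss of uniqueness after a finite time singularity for SQG}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find compactly supported initial conditions for the unforced surface quasi-geostrophic equation (SQG) in $\R^2$, in a class where the equation is locally well-posed, that determine the evolution only for a finite time $T$. Before $T$ the solution is classical, and it is the only weak solution whose Hamiltonian does not exceed its initial value. At $T$ its gradient blows up. After $T$ it has infinitely many continuations that conserve the Hamiltonian, and others that dissipate it.
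\end{abstract}

\tableofcontents

\section{Introduction}

The SQG equation for a scalar $\theta(z,t)$, $z\in\R^2$, is
\begin{equation}\label{SQG}
\partial_t\theta+u[\theta]\cdot\nabla\theta=0,\qquad u[\theta]=\nabla^\perp\psi,\qquad \psi=\Lambda^{-1}\theta ,
\end{equation}
where $\Lambda=(-\Delta)^{1/2}$ and $\nabla^\perp=(-\partial_2,\partial_1)$. It describes the temperature at the boundary of a rotating stratified fluid \cite{Held}, and Constantin, Majda and Tabak \cite{CMT} proposed it as a two dimensional analogue of the 3D Euler equations. Regular solutions conserve the $L^q$ norms of $\theta$ and the Hamiltonian
$$\cH(\theta)=\int\theta\psi\,dz=\|\theta\|_{\dot H^{-1/2}}^2 .$$

The equation is locally well-posed in $H^s$ for $s>2$, and in the Besov spaces $B^{1+2/q}_{q,1}$, $1\le q\le\infty$ (see \cite{CMT} and \cite{WJ}). C\'ordoba and Mart\'inez-Zoroa \cite{CMZ} proved strong ill-posedness in $C^k$, $k\geq2$, and in $H^s$, $\frac32<s\le2$. See also \cite{JK} for $H^2$, and \cite{CMZO}, \cite{CMX} for the instantaneous loss of Sobolev regularity. In these results the data lie in a space where the local theory fails.

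Global weak solutions were obtained by Resnick \cite{Res} and Marchand \cite{Mar}. Buckmaster, Shkoller and Vicol \cite{BSV} showed that weak solutions with finite Hamiltonian are not unique, and more regular examples are given in \cite{DGR}, \cite{BJN}, \cite{Ham}. For non uniqueness with a force see \cite{CFMS}. The natural way of excluding solutions that gain energy is to require $\cH(\theta(t))\le\cH(\theta(0))$. We call such solutions \emph{admissible}. An admissible solution coincides with the classical one for as long as the latter exists (lemma \ref{ws}). One may then ask whether well-posed data, together with this condition, determine the evolution for all time. We prove that they do not.

A counterexample must contain a singularity. Singularities without force or boundary were recently constructed for the 3D Euler equations (\cite{OAI}, \cite{Z1}, \cite{ABC}) and for the porous media equation (\cite{Z2}, \cite{Dai}). For SQG, \cite{BJN} and \cite{CMX} list the question as open for smooth data. We therefore build the singularity that we need, and we arrange it so that uniqueness fails immediately after it.

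\subsection{The main theorems}

\begin{theorem}[Loss of uniqueness]\label{main}
For any $p>1$ there are $T>0$ and a $C^1$ solution $\theta$ of \eqref{SQG} in $\R^2\times[0,T)$, with initial conditions $\theta_0$, such that:
\begin{enumerate}
\item For each $T'<T$ and uniformly in $t\le T'$, $\theta$ is compactly supported, $\nabla\theta$ and $\nabla u[\theta]$ are bounded, and
$$|\nabla\theta(z)-\nabla\theta(z')|+|\nabla u[\theta](z)-\nabla u[\theta](z')|\le C\,\big|\log|z-z'|\big|^{-p},\qquad |z-z'|\le\tfrac12 .$$
Moreover $\limsup_{t\to T}\|\nabla\theta(t)\|_{L^\infty}=\infty$.
\item Every admissible weak solution with initial conditions $\theta_0$ equals $\theta$ in $[0,T)$.
\item For every $\delta>0$ there are infinitely many weak solutions in $C([0,\infty);\dot H^{-1/2})$ with initial conditions $\theta_0$ and constant Hamiltonian that are pairwise different at time $T+\delta$.
\end{enumerate}
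\end{theorem}

\begin{theorem}[Dissipation of the Hamiltonian]\label{diss}
For the same $\theta_0$ and any $\delta>0$ there is a weak solution $\tilde\theta\in C([0,\infty);\dot H^{-1/2})$ with non increasing Hamiltonian such that, for $t\geq T+\delta$, $\tilde\theta(t)$ is bounded in $L^1\cap L^\infty$ and $\cH(\tilde\theta(t))<\cH(\theta_0)$.
\end{theorem}

\begin{remark}
The modulus of continuity in theorem \ref{main} is summable over dyadic scales. Thus $\theta_0\in B^1_{\infty,1}$, where the local theory applies. The theorems have two limitations. The data are not smooth, and our proof does not give $C^{1,\alpha}$ data. Also, we only claim that the continuations have finite Hamiltonian just after $T$. We do not decide whether the bounded continuation is unique.
\end{remark}

\subsection{The strategy of the proof}

We add to an exact smooth solution a sequence of thin filaments, each one inside the previous one. Cascades of layers go back to C\'ordoba and Mart\'inez-Zoroa \cite{CMZ2}. The idea of seeding every layer at time zero and correcting it to an unforced solution is taken from \cite{OAI}, \cite{Z1}, \cite{Z2}. For SQG the amplitude of a high frequency wave does not grow, and we use instead the instability of temperature filaments, described in \cite{Held} and seen to cascade in the computations of \cite{Scott}, \cite{SD}.

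A filament is stable to short waves and unstable to long ones. When an outer flow stretches it, a given wave crosses the threshold slowly and grows like an Airy function. We stop while its amplitude $\rho$ is still small. The wave creates a hyperbolic point in the center of the filament, with rate $\sqrt\rho$. Near the threshold this is faster than the growth of the wave, so the next filament is stretched by a large factor while the present one is still nearly straight. We construct a pseudo-solution of high order, as in \cite{Gre}, and control the error with an energy of Arnold's type \cite{Arn}. The neutral mode is a ground state, as in \cite{Lin}.

To lose uniqueness we look for a subsolution with a positive deficit of energy, in the sense of \cite{DS}. Such subsolutions are known for singular Euler data (\cite{Sz}, \cite{Men}; see also \cite{Adm}). Here the deficit must be zero at time $T$ and grow from infinitely small scales. A stress in a region with strain $S$ extracts energy at rate $S$, while $L^2$ errors grow only at rate $\|\nabla\theta\|_{L^\infty}$. The Riesz transforms are unbounded in $L^\infty$, which is also the origin of the $C^k$ result in \cite{CMZ}, so $S$ can be much larger than $\|\nabla\theta\|_{L^\infty}$. We hide between consecutive filaments an auxiliary layer with this property, which is stretched only after $T$. The deficit passes through these layers from the smallest to the largest, and always grows faster than the errors.

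Section 2 studies one periodic filament. Section 3 localizes it and constructs the singularity. Section 4 constructs the continuations.

\subsection{Notation}

We write $(a,b)^\perp=(-b,a)$, $\{f,g\}=\nabla^\perp f\cdot\nabla g$, $a\odot b=\frac12(a\otimes b+b\otimes a)$ and $\nabla^2:R=\sum\partial_i\partial_jR_{ij}$. The norm and inner product of $\dot H^{-1/2}$ are $\|\cdot\|_*$ and $\langle\cdot,\cdot\rangle_*$, and $\|\cdot\|$ is the $L^2$ norm. A function on $\R^2$ or $\T\times\R$, where $\T=\R/2\pi\mathbb Z$, is \emph{even} if it is invariant under $z\mapsto-z$. Even solutions remain even, and their velocity vanishes at the origin. A \emph{pseudo-solution} is a solution with a small source term. We fix an even smooth $\chi:\R\to[0,1]$, equal to $1$ in $[-1,1]$ and supported in $[-2,2]$.

We set $N=\lceil500p\rceil$ and then choose large integers $D$, $M$, $J$, in this order. Constants $c,C$ may depend on them unless we say otherwise. The parameter $\e>0$ is small in terms of all of them, and $\ell=\log(1/\e)$.

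\subsection{Admissible weak solutions}

We have $\cH(\theta)=\frac1{4\pi}\iint(\psi(z)-\psi(z'))^2|z-z'|^{-3}$. Differentiating $\|\psi\|^2_{\dot H^{1/2}}$ along the flow of $\nabla^\perp\varphi$ gives, for $\theta\in L^2\cap\dot H^{-1/2}$ and $\varphi\in C_c^\infty$,
$$\int\theta\,u[\theta]\cdot\nabla\varphi=\int\Sigma[\theta]:\nabla^2\varphi,$$
$$\Sigma[\theta](z)=\frac3{8\pi}\int_0^1\!\!\int\big(\psi(z+(1-a)h)-\psi(z-ah)\big)^2\,\frac{h^\perp\odot h}{|h|^5}\,dh\,da .$$
This tensor is symmetric and traceless, and its polarization satisfies
\begin{equation}\label{bil}
\|\Sigma[\theta,\theta']\|_{L^1}\le C\|\theta\|_*\|\theta'\|_* .
\end{equation}

\begin{definition}
A weak solution is a weakly continuous map $t\mapsto\theta(t)\in\dot H^{-1/2}$ with $\partial_t\theta=\nabla^2:\Sigma[\theta]$ in the sense of distributions. It is admissible if $\cH(\theta(t))\le\cH(\theta(0))$ for all $t$.
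\end{definition}

The next lemma is the usual relative energy argument (see \cite{BDS}).

\begin{lemma}\label{ws}
Let $\theta$ be a compactly supported $C^1$ solution in $[0,T']$ with $\nabla^2\psi\in C([0,T'];C_0(\R^2))$. Then any admissible weak solution $\tilde\theta$ with the same initial conditions equals $\theta$ in $[0,T']$.
\end{lemma}

\begin{proof}
Since $\psi\in C^1_t\dot H^{1/2}$, we can mollify it, cut it off and use it as a test function. For regular functions $\int\Sigma[\theta]:\nabla^2\psi=0$, so $\cH(\theta)$ is constant. Polarizing this identity and using density gives $\int\tilde\theta\,\partial_t\psi=-2\int\Sigma[\theta,\tilde\theta]:\nabla^2\psi$. Hence
$$\frac d{dt}\langle\tilde\theta,\theta\rangle_*=\int\Sigma[\tilde\theta-\theta]:\nabla^2\psi .$$
Admissibility and \eqref{bil} give $\|\tilde\theta-\theta\|_*^2\le C\int_0^t\|\tilde\theta-\theta\|_*^2$, and Gronwall's inequality applies.
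\end{proof}

\section{A filament crossing the threshold of instability}

\subsection{The equation on the cylinder}

Let $A(t)$ be a traceless matrix, defined for $0\le t\le T\le1$, and let $\xi$ solve
$$\frac{d\xi}{dt}=-A^T\xi,\qquad \xi(0)=e_2 .$$
Given constants $g,\kappa_0>0$ we define
$$\kappa=\frac{\kappa_0}{|\xi|^2},\qquad G=g|\xi|,\qquad b=-\frac{\xi^\perp\cdot(A+A^T)\xi}{G|\xi|^2},\qquad Bz=(-\kappa\,\xi^\perp\cdot z,\ \xi\cdot z).$$
We look for solutions $W=g\,\Theta(Bz,t)$ of $\partial_tW+(Az+u[W])\cdot\nabla W=0$, where $\Theta(x,y,t)$ is defined on $\T\times\R$. The matrix $B$ has orthogonal rows and constant determinant $\kappa_0$. The first row of $\frac{d}{dt}B+BA$ is $\kappa Gb\,\xi$, and the second is zero. So, in the time $s$ given by $ds=\kappa G\,dt$, the equation becomes
\begin{equation}\label{cell}
\partial_s\Theta+\{H,\Theta\}=0,\qquad H=K_\kappa\Theta-\tfrac b2y^2,\qquad K_\kappa=(-\kappa^2\partial_x^2-\partial_y^2)^{-1/2}.
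\end{equation}
On functions of $y$ alone, $K_\kappa$ is convolution with $-\frac1\pi\log|y|$. Every such function is a solution. The filament adds to $A$ the matrix
$$A_\Theta=\nabla u[W](0)=\kappa G\,B^{-1}\,(\nabla\nabla^\perp K_\kappa\Theta)(0)\,B .$$

The following property of $A$ will be passed from each filament to the next.

\begin{definition}\label{good}
Put $m=|\xi|/|\xi(t_*)|$, $\gamma=\frac{dm}{dt}(t_*)$ and $\Gamma=\e^{-3/4}\gamma$. We say that $A\in C^J([0,T])$ is $\e$-good at $t_*$ if $t_*+1/\Gamma\le T$ and:
\begin{enumerate}
\item[(G1)] $1\le\gamma\le\e^{-6}$, $|A|\le\Gamma$ in $[0,t_*+1/\Gamma]$, and $\e^{3N}\le m\le1$ in $[0,t_*]$.
\item[(G2)] $|\partial_t^jA|\le\Gamma^{j+1}$ for $j\le J$ and $|t-t_*|\le1/\Gamma$.
\item[(G3)] There is $t_-\in[0,t_*-1/\Gamma]$ with $\int_0^{t_-}m^3dt\le\e^3/\gamma$ and, in $[t_-,t_*]$,
$$m\geq\e^{5/4},\qquad \partial_t\log m\geq\e^{1/8}\gamma,\qquad|\partial_tA|\le\Gamma^2 .$$
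\end{enumerate}
\end{definition}

In the rest of this section $A$ is $\e$-good at $t_*$. We choose $g$ and $\kappa_0$ so that
$$\kappa=\kappa_c\,m^{-2},\qquad G=G_*m,\qquad G_*=2\gamma\e^{-3},$$
where $\kappa_c>0$ is a constant defined in the next subsection. We put $s=0$ at $t_*$ and $\tau=\e s$. A dot denotes $\partial_s$, and $t(s)$ is the time that corresponds to $s$.

\begin{lemma}\label{coef}
For $|\tau|\le\ell$ and $j\le J$,
\begin{equation}\label{coefw}
|\partial_\tau^j(\kappa-\kappa_c+\e^2\tau)|+|\partial_\tau^jb|\le C\e^{9/4},\qquad |\dot\kappa|+|\dot b|\le C\e^3 .
\end{equation}
Fix $\tau_0<0$ and put $s_0=\tau_0/\e$ and $\Delta=\min(1,\kappa-\kappa_c)$. In $[t_-,t(s_0)]$, $\kappa$ decreases and
\begin{equation}\label{coefm}
\Delta\geq c\e^2,\qquad |b|\le C\e^{1/4}\Delta,\qquad|\dot b|\le|\dot\kappa|/\kappa .
\end{equation}
In $[0,t_-]$ we have $\int\kappa^{-2}ds\le C$. Finally, in $[0,t_*]$ the quantities $\kappa$, $|b|$, $|s|$ are at most $\e^{-C}$, with $C$ depending only on $N$.
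\end{lemma}

\begin{proof}
We have $\dot\kappa=-2\partial_t\log m/G$, which equals $-\e^3$ at $t_*$, and $|b|\le C\Gamma/G\le C\e^{9/4}/m$. The range $|\tau|\le\ell$ lies in $|t-t_*|\le C\ell\e^2/\gamma$. There, by (G2), each $\tau$ derivative gains a factor $\Gamma\e^2/\gamma=\e^{5/4}$, and $\partial_t\log m=\gamma(1+O(\e^{1/2}\ell))$. This proves \eqref{coefw}.

In $[t_-,t(s_0)]$, if $\Delta<1$ then $m\geq c$ and $|b|\le C\e^{9/4}$. Otherwise $|b|\le C\e$. Also $|\partial_tb|\le C\Gamma^2/G\le C\e^{1/4}\gamma$, whereas $|\partial_t\kappa|/\kappa\geq\e^{1/8}\gamma$. This proves \eqref{coefm}. Finally $\int\kappa^{-2}ds=\kappa_c^{-1}G_*\int m^3dt$, and the last claim follows from (G1).
\end{proof}

\subsection{The neutral mode}

Fix an even smooth $f(y)$, equal to $1$ for $|y|\le2$, to $0$ for $|y|\geq3$, and non increasing for $y>0$. Let $\Psi=K_\kappa f$ and $U=-\Psi'$. Then
$$U(y)=\frac1\pi\int_0^\infty|f'(a)|\log\Big|\frac{y+a}{y-a}\Big|\,da .$$
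So $U$ is odd and positive for $y>0$, $\Omega:=U'(0)>0$, and $q:=-f'/U$ is smooth, even and non negative. We write $\Psi_b=\Psi-by^2/2$ and $U_b=U+by$.

The operator $K^{(k)}=(k^2-\partial_y^2)^{-1/2}$ has a positive kernel. Hence the compact self-adjoint operator $\sqrt qK^{(k)}\sqrt q$ has a simple top eigenvalue $\mu(k)$, with an even non negative eigenfunction. Since $\partial_kK^{(k)}$ is negative definite, $\mu'<0$. Also $\mu\to0$ as $k\to\infty$, and $\mu\to\infty$ as $k\to0$ because $\int q>0$. We define $\kappa_c$ by $\mu(\kappa_c)=1$. There is then a smooth even $\phi>0$ with $\phi=K^{(\kappa_c)}(q\phi)$.

Let $K_\kappa^{\neq}$ be $K_\kappa$ composed with the projection on functions with zero mean in $x$, and let $\mathcal Z$ be the span of $\sqrt q\phi\cos x$ and $\sqrt q\phi\sin x$. Expanding in Fourier series in $x$, we get for $w\in L^2(\T\times\R)$
\begin{align}
\langle K^{\neq}_{\kappa}\sqrt qw,\sqrt qw\rangle&\le(1-c\Delta)\|w\|^2\qquad(\kappa\geq\kappa_c),\label{gap1}\\
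\langle K^{\neq}_{\kappa_c}\sqrt qw,\sqrt qw\rangle&\le\|w\|^2-c\,\mathrm{dist}(w,\mathcal Z)^2 .\label{gap2}
\end{align}

We describe perturbations of $f$ by their level curves. Let $\mathcal Y$ be the space of smooth functions $h(x,Y)$, $x\in\T$, $1\le|Y|\le4$, with zero mean in $x$ and $h(-x,-Y)=-h(x,Y)$. For small $h\in\mathcal Y$ define $\Theta_h(x,Y+h(x,Y))=f(Y)$, extended by $1$ between the two bands and by $0$ outside. It is even, and it solves \eqref{cell} if
$$\partial_sh=\mathcal F(h,\kappa,b):=\partial_x\big[H(x,Y+h)\big],\qquad H=K_\kappa\Theta_h-\tfrac b2y^2 .$$
The map $\mathcal F$ takes values in $\mathcal Y$ and vanishes at $h=0$. It has Taylor expansions of every order, with a finite loss of derivatives. Its linear part is $h\mapsto-\partial_x(U_bh+K_\kappa(f'h))$. Let $\cA$ be this operator at $(\kappa,b)=(\kappa_c,0)$, $\cA'$ its $\kappa$ derivative, and $\mathcal B$ the quadratic part of $\mathcal F$ at the same point. Put
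$$h_0=c_0\frac{\phi\cos x}{U},\qquad c_0=-\frac1{\Omega\phi(0)},\qquad \Pi(F)=\int F\,q\phi\sin x\,dx\,dY .$$

\begin{lemma}\label{fred}
$\cA h_0=0$. The equation $\cA h=F\in\mathcal Y$ is solvable in $\mathcal Y$ if $\Pi(F)=0$, with a linear solution operator bounded in every $H^k$. There is $h_1\in\mathcal Y$ with $\cA h_1=h_0$, $\Pi(h_1)\ne0$ and
$$c_1^3:=-\Pi(\cA'h_0)/\Pi(h_1)>0 .$$
Moreover $\Pi(\mathcal B(h_0,h_0))=0$.
\end{lemma}

\begin{proof}
With $\varphi=Uh$ we have $\cA h=-\partial_x(\varphi-K_{\kappa_c}(q\varphi))$. On even functions with zero mean in $x$, the operator $1-K_{\kappa_c}q$ is Fredholm, with kernel $\phi\cos x$ and cokernel $q\phi\cos x$. This gives the first two claims.

Take $h_1=\varphi_1(Y)\sin x/U$, where $\varphi_1$ is the odd solution of $(1-K^{(\kappa_c)}q)\varphi_1=-c_0\phi/U$. The function $w=\sqrt q\varphi_1$ is odd and not zero, so
$$c_0\Pi(h_1)=-\pi\langle(1-\sqrt qK^{(\kappa_c)}\sqrt q)w,w\rangle<0 .$$
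On the other hand $c_0\Pi(\cA'h_0)=-\pi c_0^2\langle\partial_kK^{(k)}q\phi,q\phi\rangle>0$ at $k=\kappa_c$. Finally, by translation invariance, $\mathcal B(h_0,h_0)$ contains only the modes $e^{\pm2ix}$.
\end{proof}

\subsection{The pseudo-solution}

The Airy function $\mathrm{Bi}$ is positive and increasing in $[-1,\infty)$. For $\tau\geq\tau_0:=-1/c_1$ we define $r,\zeta,Z$ by
$$r=\e^D\,\mathrm{Bi}(c_1\tau),\qquad \zeta'=r-\zeta^2,\quad\zeta(\tau_0)=0,\qquad Z=\int_{\tau_0}^\tau\zeta .$$
Thus $r''=c_1^3\tau r$, $0\le\zeta\le\sqrt r$, and $\zeta$ increases. The ratio $a=\zeta/\sqrt r$ satisfies $a'=\sqrt r(1-a^2)-ar'/(2r)$. Integrating,
$$\int_{\tau_0}^\tau\sqrt r\le Z+1+\tfrac12\log\frac{r(\tau)}{r(\tau_0)}\le Z+C(1+|\tau|^{3/2}).$$
Define $\tau_1,\tau_2$ by $Z(\tau_1)=N\ell$ and $Z(\tau_2)=2N\ell$, and put $s_i=\tau_i/\e$. We call $[s_0,s_2]$ the \emph{window}. The left side above exceeds $1/\e$ at some $\tau\le C\ell^{2/3}$, so $\tau_2\le C\ell^{2/3}$. Therefore, in the window,
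\begin{equation}\label{airy}
\frac{r'}r\le C\ell^{1/3},\qquad\int\sqrt r\,d\tau\le C\ell,\qquad r\le\ell^3,\qquad \zeta\geq1\ \text{ if }Z\geq\ell .
\end{equation}
In particular $\tau_2-\tau_1\geq1/\ell$. The function $\nu=\e\,(r+\ell^{2/3})^{1/2}$ satisfies
\begin{equation}\label{nu}
\int_{s_0}^{s_2}\nu\,ds\le C\ell,\qquad|\dot\nu|\le C\nu^2,\qquad|\kappa-\kappa_c|+|b|\le C\nu^2 .
\end{equation}

To localize the filament we will need to switch the wave off, so we include a parameter $\sigma\in[0,1]$. Let $\cS^a$ be the class of functions $F(\sigma,\tau)\in\mathcal Y$ that vanish at $\sigma=0$ and satisfy
$$\|\partial_\sigma^i\partial_\tau^jF\|_{C^k}\le C\ell^C\e^ar(\tau)$$
in the window, for all $i,k$ and for all $j$ up to a finite order. This order is $J$ at the start and decreases by at most two in each step below.

\begin{lemma}\label{pseudo}
If $J$ is large in terms of $M$, there is $h$ with $h-\sigma\e^2rh_0\in\cS^{9/4}$ and $\partial_sh-\mathcal F(h,\kappa,b)\in\cS^M$.
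\end{lemma}

\begin{proof}
Write $\mathrm{Res}(h)=\e\partial_\tau h-\mathcal F(h,\kappa,b)$. For a scalar function $\rho(\tau)$ put $\mathcal J\rho=\rho h_0+\e\rho'h_1$, so that $(\e\partial_\tau-\cA)\mathcal J\rho=\e^2\rho''h_1$. Start with $h=\sigma\e^2\mathcal Jr+w$, where $w\in\cS^4$. By \eqref{coefw},
$$\mathrm{Res}(h)=\e^4\big[\sigma r''h_1+\sigma\tau r\cA'h_0-\sigma^2r^2\mathcal B(h_0,h_0)\big]-\cA w\quad\text{modulo }\cS^{17/4}.$$
The functional $\Pi$ vanishes on the bracket, so we can choose $w$ to cancel it.

Suppose now that $h-\sigma\e^2rh_0\in\cS^{9/4}$ and $F=\mathrm{Res}(h)\in\cS^a$, with $a\geq17/4$. For $\rho h_0\in\cS^{a-2}$ and $w\in\cS^a$, Taylor's formula gives, modulo $\cS^{a+1/4}$,
$$\mathrm{Res}(h+\mathcal J\rho+w)=F+\e^2\big[\rho''h_1+\tau\rho\cA'h_0-2\sigma r\rho\,\mathcal B(h_0,h_0)\big]-\cA w .$$
We solve $\rho''-c_1^3\tau\rho=F_1:=-\e^{-2}\Pi(F)/\Pi(h_1)$ by
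$$\rho(\tau)=r(\tau)\int_{\tau_0}^\tau r(\tau')^{-2}\int_{\tau_0}^{\tau'}rF_1\,d\tau''d\tau' .$$
Since $r$ increases, $\rho h_0\in\cS^{a-2}$. Lemma \ref{fred} then gives $w\in\cS^a$ that cancels the right side. After at most $4M$ steps we are done.
\end{proof}

Write the residual as $\partial_x\tilde e$, where $\tilde e$ has zero mean in $x$. Let $e(x,y)$ be $\tilde e$ times a cutoff equal to $1$ near $2\le|Y|\le3$, expressed in the variables $(x,y)$. Put $\Theta_a=\Theta_h$ and $\tilde H=K_\kappa\Theta_a-\frac b2y^2+e$. Near $2\le|Y|\le3$ the function $Y(x,y,s)$ is transported exactly by $\nabla^\perp\tilde H$, and therefore so is $\Theta_a=f(Y)$. In the window,
\begin{equation}\label{apbounds}
\|h\|_{C^7}+\|\Theta_a-f\|_{H^7}\le C\nu^2,\qquad\|e\|_{H^7}\le\e^{M-1},\qquad|\nabla(\tilde H-\Psi_b(Y))|\le C\nu^3 ,
\end{equation}
where the last bound holds for $2\le|Y|\le3$. To see it, consider $\tilde H(x,Y+h)-\Psi_b(Y)$. Its $x$ derivative is $\partial_sh=O(\nu^3)$, and its mean in $x$ is $O(\nu^4)$, because the part linear in $h$ has zero mean. Both statements hold with one more derivative.

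For small $\e$ the constants in \eqref{nu} and \eqref{apbounds} do not depend on $M$ or $J$, since the corrections carry an extra power of $\e$. Before the window, that is in $[0,t(s_0)]$, we use instead $\Theta_a=f$, $Y=y$, $\tilde H=\Psi_b$ and $e=0$.

\subsection{Estimates for the error}

In this subsection the exponent $C$ in $\e^{-C}$ depends only on $N$ before the window, and only on $N$ and $D$ in the window. All the estimates hold in both directions of time.

\begin{lemma}\label{linear}
Let $v\in C_sH^5$, with bounded support in $y$, solve
$$\partial_sv+\{\tilde H,v\}+\{K_\kappa v,\Theta_a\}=F$$
in an interval that lies either in the window or before it. Then $\|v(s)\|\le\e^{-C}(\|v(s')\|+\sup\|F\|)$ for any $s,s'$ in that interval.
\end{lemma}

\begin{proof}
In $[0,t_-]$ we have $\frac d{ds}\|v\|^2=\langle[\partial_xK_\kappa,f']v,v\rangle+2\langle F,v\rangle$. The symbol of $\partial_xK_\kappa$ is Lipschitz in the frequency dual to $y$, with constant $C\kappa^{-2}$. So the commutator has norm at most $C\kappa^{-2}$, and lemma \ref{coef} gives the result.

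For the remaining times $b$ is small. Write $D_s=\partial_s+\{\tilde H,\cdot\}$. Solve $D_sv_0=F$ with $v_0(s')=v(s')$, and, in $2\le|Y|\le3$, $D_s\eta=-\{K_\kappa v,Y\}$ with $\eta(s')=0$. Then $v=v_0+v_1$ with $v_1=f'(Y)\eta$, and $\varrho:=\sup\|v_0\|$ already satisfies the desired bound. Put
$$P=\int|f'U_b|(Y)\,\eta^2,\qquad Q=P-\langle K^{\neq}_\kappa v_1,v_1\rangle .$$
We can write $v_1=\sqrt{q_a}\,w$, with $q_a=-(f'/U_b)(Y)$ and $\|w\|^2=P$. Split $K_\kappa v_1=\bar\psi+\psi_{\neq}$ into its mean in $x$ and the rest.

The operator $\nabla K_\kappa$ is bounded in $L^2$, and $\|\partial_\kappa K^{\neq}_\kappa\|\le\kappa^{-2}$. Using $D_sY=0$, $D_sv_1=-\{K_\kappa v,\Theta_a\}$ and $\int\psi_{\neq}\{\psi_{\neq},\Theta_a\}=0$, we obtain
\begin{align}
\tfrac12\dot P&=-\int v_1\{\bar\psi+\psi_{\neq},\Psi_b(Y)\}+O\big(|\dot b|P+\varrho\sqrt P\big),\label{Pdot}\\
\tfrac12\tfrac d{ds}\langle K^{\neq}_\kappa v_1,v_1\rangle&=-\int v_1\{\psi_{\neq},\tilde H\}-\int\psi_{\neq}\{\bar\psi,\Theta_a\}+O\big(|\dot\kappa|\kappa^{-2}P+\varrho\sqrt P\big).\nonumber
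\end{align}
Subtracting, and writing $\bar v_1$ for the mean of $v_1$ in $x$,
\begin{equation}\label{Qdot}
|\dot Q|\le C\Big(\sup|\nabla(\tilde H-\Psi_b(Y))|+|\dot b|+\frac{|\dot\kappa|}{\kappa^2}\Big)P+C\sup|\partial_xY|\,\|\bar v_1\|\sqrt P+C\varrho\sqrt P .
\end{equation}

In $[t_-,t(s_0)]$ both suprema vanish. Also $q_a\le(1+C|b|)q$, so \eqref{gap1} and \eqref{coefm} give $Q\geq c\Delta P$. Since $\int|d\kappa|/(\kappa\Delta)\le C\ell$, Gronwall's inequality gives the result there.

In the window let $X=\mathrm{dist}(w,\mathcal Z)$. The square root of a non negative $C^2$ function with compact support is Lipschitz, so $|\sqrt{q_a}-\sqrt q|\le C\nu^2$. By \eqref{gap2} and \eqref{nu},
$$Q\geq cX^2-C\nu^2P,\qquad \|\bar v_1\|\le C(X+\nu^2\sqrt P).$$
The main term in \eqref{Pdot} is $\int v_1U\partial_xK_\kappa v_1+O(\nu^2P)$. This integral vanishes if $v_1\in\sqrt q\mathcal Z$, because the integrand is then a derivative in $x$. Hence
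$$|\dot P|\le C(X\sqrt P+\nu^2P+\varrho\sqrt P).$$
For $C_1$ large, $E=Q+C_1\nu^2P$ satisfies $c(X^2+\nu^2P)\le E\le CP$. By \eqref{coefw}, \eqref{apbounds} and \eqref{Qdot},
$$|\dot E|\le C(\nu^3P+\nu^2X\sqrt P+\varrho\sqrt P)\le C\nu E+C\varrho\,\nu^{-1}\sqrt E .$$
We conclude using $\int\nu\,ds\le C\ell$.
\end{proof}

Let $\Theta^\sigma$ be the solution of \eqref{cell} that equals $\Theta_a$ at $s=s_1$. It is even, and $\Theta^0=f$.

\begin{lemma}\label{exact}
If $D$ is large in terms of $N$, and $M$ in terms of $N$ and $D$, then $\Theta^\sigma$ exists in $[0,t(s_2)]$ and:
\begin{enumerate}
\item $\|\Theta^\sigma-\Theta_a\|_{H^5}\le\e^D$ in the window, and $\|\Theta^\sigma-f\|_{H^5}\le\e^{D/2}$ before it.
\item $\Theta^\sigma=1$ for $|y|\le1$, and $\Theta^\sigma=0$ for $|y|\geq4$.
\item $W=g\Theta^\sigma(Bz)$ satisfies $|\nabla W|+|\nabla u[W]|\le CG(t)$. The $C^{J+20}$ norm of $\Theta^\sigma$ in $(\sigma,x,y)$ is at most $\exp(\e^{-10})$.
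\item $|\partial_t^jA_{\Theta^\sigma}|\le CG_*^{j+1}$ for $j\le1$ in the window, and for $j\le J$ if $|s-s_1|\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The difference $v=\Theta^\sigma-\Theta_a$ solves the equation of lemma \ref{linear} with $F=\{e,\Theta_a+v\}-\{K_\kappa v,v\}$. Consider
$$\mathcal N^2=\sum_{i+j=5}\nu^{2j}\|\partial_x^i\partial_y^jv\|^2 .$$
Before the window we take for $\nu$ a fixed power of $\e$ such that $\int\nu(1+|b|)ds\le1$.

Let $H_a=\tilde H-e$. We have $|\nabla\partial_xH_a|\le C\nu^2$ and $|\partial_y^2H_a|\le C(1+|b|)$. So the commutators with the transport by $H_a$ contribute $C\nu(1+|b|)\mathcal N^2$ at top order. The multiplier $\nabla^\perp K_\kappa$ is antisymmetric. Its symbol is homogeneous of degree zero, and hence satisfies
\begin{equation}\label{symbol}
|\mathsf m(k+k')-\mathsf m(k)|\le C(\kappa+\kappa^{-1})^C\min(1,|k'|/|k|).
\end{equation}
Its commutator with $\nabla\Theta_a$ therefore maps $H^{-1}$ to $L^2$, and the term $\{K_\kappa v,\Theta_a\}$ contributes only at lower order. We get
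$$|\dot{\mathcal N}|\le C\nu(1+|b|)\mathcal N+\e^{-C}\big(\|v\|_{H^4}+\|v\|_{H^5}^2+\|e\|_{H^7}\big).$$
We integrate, interpolate $H^4$ between $L^2$ and $H^5$, and apply lemma \ref{linear}. As long as $\|v\|_{H^5}\le1$ this gives
$$\sup\|v\|_{H^5}\le\e^{-C}\big(\|v(s')\|_{H^5}+\sup\|v\|_{H^5}^2+\sup\|e\|_{H^7}\big).$$
In the window we start from $v(s_1)=0$, and a continuity argument gives $\|v\|_{H^5}\le\e^{M-C}$. It follows that $\|\Theta^\sigma(s_0)-f\|_{H^5}\le C\e^D$. Going backwards from $s_0$ we get the bound $\e^{D-C}$, where $C$ depends only on $N$. This proves 1.

The time integral of the vertical velocity is then $o(1)$, which proves 2. The first part of 3 follows from 1, since $D/2$ exceeds the powers of $\kappa$ that appear. For the second part we use the standard tame $H^k$ estimates in the variable $z$, over one period, for the equation and its $\sigma$ derivatives. We start at $s_1$, where all norms are bounded, and use $\int(|A|+G)dt\le C\e^{-9}$.

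The same estimates show that every $H^k$ norm of $\Theta^\sigma$ is bounded by a constant for $|s-s_1|\le1$. Since $\Gamma\le G_*$, we obtain 4 by differentiating \eqref{cell} and using (G2).
\end{proof}

\subsection{The stretching in the center of the filament}

We set $Z=0$ before the window, and write $\Theta=\Theta^1$.

\begin{lemma}\label{next}
Let $t(s_1+1)\le T'\le t(s_2)$, and let $A'$ be traceless with
$$\|A'-A-A_\Theta\|_{C^J([0,T'])}\le\exp(-\e^{-20}).$$
Then the corresponding vector $\xi'$ satisfies $|\xi'|=(1+o(1))|\xi|e^Z$ in $[0,T']$, and $A'$ is $\e^{3/2}$-good at $t(s_1)$.
\end{lemma}

\begin{proof}
Since $\int|A'|dt\le C\e^{-9}$, the perturbation changes $\xi'$ and $\partial_t\xi'$ by less than any power of $\e$. So we may compute them with $A'=A+A_\Theta$. Write $\xi'=B^Tw$. Then $w=(0,1)$ at $t=0$, $|\xi'|^2=|\xi|^2(\kappa^2w_1^2+w_2^2)$, and
$$\dot w_1=H_{xy}w_1-H_{xx}w_2,\qquad\dot w_2=H_{yy}w_1-H_{xy}w_2,$$
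where the derivatives of $H$ are evaluated at the origin.

Before the window this system is an $O(\e^{D/2})$ perturbation of one with $H_{xx}=H_{xy}=0$. The latter fixes $(0,1)$, and its propagator is bounded by $\e^{-C}$, with $C=C(N)$. For $D$ large, $w-(0,1)$ and $\kappa w_1$ are therefore $O(\e^2)$.

In the window, $K_{\kappa_c}(-f'h_0)=c_0\phi\cos x$. So lemmas \ref{pseudo} and \ref{exact} give
$$H_{xx}=\e^2r/\Omega+O(\e^{9/4}\ell^C),\qquad H_{yy}=-\Omega+O(\e^2\ell^C),\qquad H_{xy}=O(\e^2\ell^C).$$
As long as $\tilde\zeta=-\Omega w_1/(\e w_2)$ is bounded by $\ell^2$, it satisfies
$$\partial_\tau\tilde\zeta=r-\tilde\zeta^2+O(\e^{1/5}),\qquad\partial_\tau\log w_2=\tilde\zeta+O(\e^{1/5}).$$
Since $\zeta\geq0$, comparison with the equation for $\zeta$ gives $|\tilde\zeta-\zeta|\le\e^{1/6}$ in the whole window. Hence
\begin{equation}\label{rate}
\partial_\tau\log|\xi'|=\zeta+O(\e^{1/6}),
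\end{equation}
and the first claim follows.

We now check definition \ref{good} with $\e'=\e^{3/2}$. By \eqref{rate} and \eqref{airy},
$$c\,\e G_*\le\gamma'\le\ell^2\e G_*,\qquad\Gamma'\geq c\,\e^{-1/8}G_* .$$
So $1\le\gamma'\le\e^{-9}=(\e')^{-6}$, and the bounds for $A'$ and its derivatives follow from lemma \ref{exact} and (G2). We have $m'\geq c\e^{4N}\geq(\e')^{3N}$. Also $m'\le C\e^{N-1}$ while $Z\le\ell$, and $m'$ increases afterwards. This gives (G1) and (G2).

For (G3) let $t'_-$ be the time at which $m'=(\e')^{5/4}$. After it $Z\geq\ell$, so $\partial_t\log m'\geq c\,\e G_*\geq(\e')^{1/8}\gamma'$. The window lasts at most $\ell/(\e G_*)\le\ell^3/\gamma'$, and thus
$$\int_0^{t'_-}(m')^3dt\le C\e^{3N-3}+(\e')^{15/4}\ell^3/\gamma'\le(\e')^3/\gamma' .\qedhere$$
\end{proof}

\section{The singular solution}

\subsection{Adding a layer to an exact solution}

We say that $\theta$ has \emph{size $L$} in $[0,T]$, $T\le1$, if it is a smooth, even, compactly supported solution of \eqref{SQG}, constant in $|z|\le e^{-L}$, with
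$$\|\nabla\theta\|_{L^\infty}+\|\nabla u[\theta]\|_{L^\infty}\le L,\qquad\|\theta\|_{H^{J+20}}\le e^L .$$

Let $A=\nabla u[\theta](0)$. A \emph{strip} for $\theta$ consists of constants $g,\kappa_0$ and a smooth function $\Xi(\bar x,x,y,t)$ such that:
\begin{itemize}
\item For each $\bar x\in\R$, $\Xi(\bar x,\cdot)$ is an even solution of \eqref{cell}.
\item $\Xi$ is even in $\bar x$, supported in $|\bar x|\le6$, $|y|\le4$, and constant in $|\bar x|,|y|\le1$.
\item $g^{\pm1}$, $\kappa_0^{\pm1}$ and the $C^{J+20}$ norm of $\Xi$ in $(\bar x,x,y)$ are at most $e^{(J+22)L}$.
\end{itemize}
We call $g\,\Xi(\bar x,Bz,t)$, with $\bar x$ fixed, a \emph{frozen profile}.

\begin{lemma}\label{local}
Let $\theta$ have size $L$ in $[0,T]$, with $L$ large, and let $\Xi$ be a strip for $\theta$. There are $\cR$ and $\lambda$, with $e^{20L}\le\cR\le\lambda\le e^{CL}$, such that
$$W(z,t)=\frac g\lambda\,\Xi(x/\cR,x,y,t),\qquad(x,y)=\lambda Bz,$$
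has the following properties.
\begin{enumerate}
\item $W$ is supported in $|z|\le e^{-L}$ and $\|W\|\le1/\lambda$. At each point, $\nabla W$ and $\nabla u[W]$ differ by at most $e^{-L}$ from their values at $\lambda z$ for the frozen profile with $\bar x=x/\cR$.
\item $\theta+W$ is a pseudo-solution of \eqref{SQG} in $[0,T]$, with a source of $L^2$ norm at most $\lambda^{-2}e^{-10L}$.
\item Suppose that in $[0,T']\subset[0,T]$ the gradients of the frozen profiles and of their velocities are at most $L$. Then the solution $\theta'$ with initial conditions $\theta(0)+W(0)$ has size $CL$ in $[0,T']$. The error $\mathsf e=\theta'-\theta-W$ satisfies $\|\mathsf e\|+\|\nabla\mathsf e\|_{L^\infty}+\|\nabla u[\mathsf e]\|_{L^\infty}\le e^{-L}$, and
$$\|\nabla u[\theta'](0)-A-A_{\Xi(0,\cdot)}\|_{C^J([0,T'])}\le e^{-L}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof $O(a)$ means a quantity bounded by $e^{CL}a$, with $C$ depending only on $J$. We will choose $\cR=e^{C_1L}$ and $\lambda=e^{C_2L}$, with $1\ll C_1\ll C_2$. The quantities $|\xi|^{\pm1}$, $B^{\pm1}$, and the time derivatives of $A$ up to order $J+5$, are $O(1)$.

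Let $w_0(x,y)=\Xi(x/\cR,x,y)$, a function on $\R^2$, and let
$$\mathcal C=\nabla^\perp K_\kappa w_0-(\nabla^\perp K_\kappa\Xi)(x/\cR,x,y).$$
Take the Fourier transform of $\Xi$, with frequencies $\eta\in\R$ and $k\in\mathbb Z\times\R$. Then $\mathcal C$ is obtained by inserting the factor $\mathsf m(k+\eta e_1/\cR)-\mathsf m(k)$. By \eqref{symbol} this factor is $O(|\eta|^{3/4}\cR^{-3/4}|k|^{-3/4})$, and the same holds for its $\kappa$ derivatives. The function $|k|^{-3/4}$ is locally integrable, and $\hat\Xi$ is bounded and decays to order $J+20$. So $\mathcal C$ and its space-time derivatives up to order $J+5$ are $O(\cR^{-3/4})$. This proves 1.

Each $\Xi(\bar x,\cdot)$ solves \eqref{cell}. So every term in the residual of $w_0$ contains either $\mathcal C$ or $\cR^{-1}\partial_{\bar x}\Xi$. The residual is supported in a set of area $O(\cR)$. Thus it is $O(\cR^{-1/4})$ in $L^2$, together with its space-time derivatives up to order $J+4$. It contributes $O(\lambda^{-2}\cR^{-1/4})$ to the source in 2.

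The other terms of that source are $(u[\theta]-Az)\cdot\nabla W$ and $u[W]\cdot\nabla\theta$. Both are $O(\lambda^{-3}\cR^3)$ in $L^2$. For the first we use that $W$ is supported in $|z|=O(\cR/\lambda)$. For the second we use that $\|W\|_{L^1}=O(\cR\lambda^{-3})$ and that $\nabla\theta=0$ in $|z|\le e^{-L}$. This proves 2.

To prove 3 we use a continuity argument, assuming $\|\nabla u[\theta']\|_{L^\infty}\le3L$ and that the errors $v$ and $E$ below have norm at most $1$. Write $\theta'=\vartheta+w$, where $\vartheta$ and $w$ are transported by $u[\theta']$ from $\theta(0)$ and $W(0)$. Then $\vartheta$ is constant in $|z|\le e^{-4L}$, and $w$ is supported in $|z|=O(\cR/\lambda)$. On the support of $\nabla\vartheta$, $u[w]$ is the convolution of $w$ with a smooth kernel, and it is $O(\cR\lambda^{-3})$ with its derivatives. The function $v=\vartheta-\theta$ solves
$$\partial_tv+u[\vartheta]\cdot\nabla v+u[v]\cdot\nabla\theta=-u[w]\cdot\nabla\vartheta,\qquad v(0)=0 .$$
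In the $\dot H^k$ energy estimate, the terms of top order have coefficient $CL$, and those of lower order have coefficient $O(1)$. By induction on $k$, $\|v\|_{H^{J+6}}=O(\cR\lambda^{-3})$.

Next write $w=g\lambda^{-1}(w_0+E)(\lambda Bz)$. Then $w_0+E$ solves \eqref{cell} in $\R^2$, with the extra velocity $\lambda B(u[\vartheta]-Az)$ in the time $t$. On the supports this velocity is $O(\cR^2/\lambda)$ in $C^{J+4}$. We make the same energy estimates for $E$, in the variable $\lambda z$. The coefficient of top order is again $CL$, by hypothesis. The functions $w_0$ and $\nabla^\perp K_\kappa w_0$ enter only through their $C^{J+5}$ norms, which are $O(1)$. Hence
$$\|E\|_{H^{J+4}}=O(\cR^{-1/4}+\cR^3/\lambda).$$
This closes the continuity argument and bounds $\mathsf e$.

The vertical velocity in the variables $(x,y)$ is $O(1)$ on the supports. So $E$ is supported in $|y|=O(1)$, and the term $by\partial_xE$ has an $O(1)$ coefficient. We may therefore differentiate the two equations in time. By induction on $j\le J$,
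$$\|\partial_t^jv\|_{H^{J+6-j}}=O(\cR^C\lambda^{-3}),\qquad\|\partial_t^jE\|_{H^{J+4-j}}=O(\cR^{-1/4}+\cR^C/\lambda).$$
Together with the bound for $\mathcal C$, this gives the estimate for $\nabla u[\theta'](0)$. Finally, $\|\theta'(0)\|_{H^{J+20}}\le e^{CL}$, and the tame estimate propagates a bound of this form.
\end{proof}

\subsection{The auxiliary layers}

Let $\chi_1\geq0$ be even, smooth, supported in $2\le|y|\le3$, and equal to $1$ near $\pm\frac52$. Let $\varphi_L$ be a standard mollifier at scale $e^{-L}$. Define
$$f_L=c_2\,\chi_1\cdot\Big(\varphi_L*\big||y|-\tfrac52\big|-c_L\Big).$$
We choose $c_L\in[0,1]$ so that $\int f_Ly^{-2}dy=0$, and the absolute constant $c_2>0$ so that $|f_L'|\le1$. We have $f_L''=2c_2\sum_\pm\varphi_L(y\pm\frac52)+O(1)$, where now $O(1)$ means bounded. So $\Psi_L=K_\kappa f_L$, for which $\Psi_L''=-\frac1\pi f_L''*\log|y|$, satisfies
\begin{equation}\label{corner}
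\Psi_L''(0)=0,\qquad|\Psi_L''|\le CL,\qquad\Psi_L''\geq cL\quad\text{for }|y-\tfrac52|\le e^{-L}.
\end{equation}
The profile $gf_L(\xi\cdot z)$ has gradient at most $G$. The Hessian of its stream function is $G\Psi_L''\,\hat\xi\otimes\hat\xi$, where $\hat\xi=\xi/|\xi|$. In particular $A_{f_L}=0$.

\subsection{The iteration}\label{iter}

Let $\e_{n+1}=\e_n^{3/2}$, with $\e_1$ small. We construct solutions $\theta_n^-$ of size $\e_n^{-100}$ such that $\nabla u[\theta_n^-](0)$ is $\e_n$-good at a time $t_n$.

For $\theta_1^-$ take smooth compactly supported initial conditions that are odd in each variable, vanish near the origin, and have $\partial_1u_1(0)>1$. For a short time, $\nabla u(0)$ is diagonal with $\partial_1u_1(0)\geq1$. If $t_1$ is in the interior of this time interval and $\e_1$ is small, definition \ref{good} holds with $t_-=0$.

Given $\theta_n^-$, we apply section 2 with $\e=\e_n$ and $t_*=t_n$, and we define
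$$t_{n+1}=t(s_1),\qquad t_{n+1}^+=t(s_1+1),\qquad I_n=[t(s_2-1),t(s_2)],\qquad T_n=t(s_2).$$

\emph{Step 1: the filament.} Put $\Xi=\chi(\bar x/3)\,\Theta^{\chi(\bar x)}$. For $|\bar x|\le2$ this is one of the solutions $\Theta^\sigma$, and for $|\bar x|\geq2$ it is a multiple of $f$. By lemma \ref{exact} it is a strip, and lemma \ref{local} applies in $[0,T_n]$ with $L=\e_n^{-100}$. We obtain a solution $\theta_n^+$ of size $C\e_n^{-100}$ in $[0,T_n]$.

\emph{Step 2: the auxiliary layer.} Let $L_n=\e_n^{-125}$. We apply lemma \ref{local} to $\theta_n^+$ in $[0,T_n]$, with $L=L_n$, $\kappa_0=1$ and $\Xi=\chi(\bar x)f_{L_n}(y)$. We choose $g$ so that $\max_{[0,T_n]}G=L_n$. By lemma \ref{next},
\begin{equation}\label{Gaux}
G\geq cL_n\ \text{ in }I_n,\qquad G\le C\e_n^NL_n\ \text{ in }[0,t^+_{n+1}].
\end{equation}
Call $W_n$ the resulting layer and $\lambda_n$ its frequency. By \eqref{corner} and \eqref{Gaux}, part 3 of lemma \ref{local} applies in $[0,t_{n+1}^+]$. It gives a solution $\theta_{n+1}^-$ of size $CL_n\le\e_{n+1}^{-100}$. Since $A_{f_{L_n}}=0$, lemma \ref{next} shows that $\nabla u[\theta^-_{n+1}](0)$ is $\e_{n+1}$-good at $t_{n+1}$.

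This completes the induction. We have $t_n<t_{n+1}<T_{n+1}\le t^+_{n+1}<\min I_n$ and $T_n-t_n\le\e_n$. So $t_n$ increases and $T_n$ decreases to the same limit $T$. The intervals $I_n$ are disjoint, lie to the right of $T$, and satisfy $|I_n|\geq\e_n^{10}$.

\begin{proof}[Proof of theorem \ref{main}, parts 1 and 2]
Let $\delta_n=\theta^+_{n+1}-\theta^+_n$. In $[0,t_n]$ the filament with index $n+1$ has $G\le C\e_{n+1}^{-9}\e_n^N$, by lemma \ref{next}. Using also \eqref{corner}, \eqref{Gaux} and lemma \ref{local}, we get in $[0,t_n]$
$$\|\delta_n\|+\|\nabla\delta_n\|_{L^\infty}+\|\nabla u[\delta_n]\|_{L^\infty}\le\e_n^{N-270},\qquad\|\delta_n\|_{C^2}+\|u[\delta_n]\|_{C^2}\le\exp(\e_n^{-151}).$$
Since $N\geq271+151p$, for $0<d\le\frac12$ we have
$$\min\big(\e_n^{N-270},\ d\exp(\e_n^{-151})\big)\le C\e_n|\log d|^{-p}.$$
To check this, consider separately $|\log d|\le2\e_n^{-151}$ and the opposite case. So in each $[0,T']$, $T'<T$, the sequence $\theta_n^+$ converges to a $C^1$ solution $\theta$ with the modulus of continuity claimed. The initial conditions are supported in a fixed ball and the velocities are bounded, so $\theta$ is compactly supported.

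At time $t_n$ the filament with index $n$ has gradient at least $cG_*\geq c\e_n^{-3}$. It lies in the ball where $\theta_n^-$ is constant, and $\sum_{k\geq n}\|\nabla\delta_k(t_n)\|_{L^\infty}\le1$. Hence $\|\nabla\theta(t_n)\|_{L^\infty}\to\infty$. Part 2 is lemma \ref{ws}.
\end{proof}

\section{Non uniqueness after the singular time}

A \emph{subsolution} in an open interval $I$ is a pair $\theta\in C(I;\dot H^{-1/2})$, $R\in C(I;L^1)$, with $R$ symmetric and traceless, such that
$$\partial_t\theta=\nabla^2:(\Sigma[\theta]+R).$$
We use the Frobenius norm for matrices.

\subsection{Extracting energy from the auxiliary layers}

\begin{lemma}\label{sub}
Fix $n_0\geq1$. There are $\bar\theta\in C([0,\infty);\dot H^{-1/2})$, bounded in $L^1\cap L^\infty$ and equal to $\theta$ in $[0,T)$, and $R$, vanishing for $t\geq T_{n_0}$, such that $(\bar\theta,R)$ is a subsolution in $(T,\infty)$ and
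$$d(t):=\cH(\theta_0)-\cH(\bar\theta(t))>8\|R(t)\|_{L^1}\quad\text{for all }t>T .$$
Moreover $d(T)=0$, and $d$ is constant for $t\geq T_{n_0}$.
\end{lemma}

\begin{proof}
\emph{The stress.} Let $\xi$ be the vector used to define $W_n$. Let $\beta_n(\cdot,t)\geq0$ be a smooth bump of integral one and radius $r_n=\lambda_n^{-1}e^{-2L_n}$, centered at $\frac52\lambda_n^{-1}\xi/|\xi|^2$. On its support $|y-\frac52|\le e^{-L_n}$ and $|x|\le\cR$.

Put $E_n=\lambda_n^{-20}$ and $S_n=c_3L_n^2$, where $c_3>0$ is a small constant. Divide $I_n$ into three equal parts, and let $[t',t'']$ be the middle one. Define a continuous function $e_n(t)$ by
$$e_n=E_n\exp\big(S_n(t-t'')/8\big)\quad\text{in }[t',t''] ,$$
linear in the other two parts, and zero outside $I_n$. We set
$$R=-\sum_{n\geq n_0}e_n(t)\,\beta_n(z,t)\big(\hat\xi\otimes\hat\xi-\tfrac12\mathrm{Id}\big),\qquad F=\nabla^2:R .$$
In $I_n$ we have $\|R\|_{L^1}\le e_n$ and $\|F\|_{L^1\cap L^\infty}\le CE_nr_n^{-4}\le C\lambda_n^{-12}$.

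\emph{The mean flow.} We use the construction of Resnick and Marchand (\cite{Res}, \cite{Mar}). For data in $L^1\cap L^\infty$ and a force in $L^1_t(L^1\cap L^\infty)$, the solutions of SQG with viscosity $\upsilon\Delta$ converge along a sequence $\upsilon\to0$, weakly in $L^2$ at every time, to a weak solution bounded in $L^1\cap L^\infty$. Let $\bar\theta$ be such a limit, with data $\theta_0$ and force $F$.

We test the mollified equation with the mollified stream function, as in \cite{IV}. The cubic term tends to $\int\bar\theta\,u[\bar\theta]\cdot\nabla\bar\psi=0$, because the three factors are in $L^3$. Hence
\begin{equation}\label{work}
d(t)=-2\int_0^t\!\!\int R:\nabla^2\bar\psi\,dz\,dt' .
\end{equation}
In particular $\bar\theta$ is strongly continuous in $\dot H^{-1/2}$. It is admissible in $[0,T]$, so it equals $\theta$ in $[0,T)$.

\emph{The errors.} We compare $\bar\theta$ in $[0,T_n]$ with the smooth pseudo-solution $\theta^\sharp=\theta_n^++W_n$. Its gradient is at most $3L_n$, and its source is at most $\lambda_n^{-2}e^{-10L_n}$ in $L^2$. The initial difference is the sum of the later layers. By lemma \ref{local} its $L^2$ norm is at most $C\exp(-20\e_n^{-150})\le\lambda_n^{-12}$. The $L^2$ estimate for the difference involves only $\|\nabla\theta^\sharp\|_{L^\infty}$. It holds for the viscous solutions up to a term $\upsilon\|\Delta\theta^\sharp\|$, and it passes to the limit. Thus
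$$\|\bar\theta-\theta^\sharp\|\le2\lambda_n^{-2}e^{-7L_n}\quad\text{in }[0,T_n].$$
Since $\|\nabla\beta_n\|\le C\lambda_n^2e^{4L_n}$, we get $|\int\beta_n\nabla^2\Lambda^{-1}(\bar\theta-\theta^\sharp)|\le1$.

The solution $\theta_n^+$ contributes at most $CL_n$ to $\int\beta_n\nabla^2\bar\psi$. By \eqref{corner}, \eqref{Gaux} and lemma \ref{local}, in $I_n$ the layer $W_n$ contributes $a\,\hat\xi\otimes\hat\xi$ with $a\geq cL_n^2$, up to an error at most $1$. For $c_3$ small, \eqref{work} therefore gives
$$\partial_td\geq S_ne_n\quad\text{in }I_n,$$
and $d$ is constant between these intervals.

\emph{The deficit.} We have
$$S_n|I_n|\geq c\,\e_n^{-240},\qquad\log(1/E_{n+1})\le CL_{n+1}\le\e_n^{-190}.$$
Hence $8e_n(t')<E_{n+1}\le E_n$. In $[t',t'']$ the deficit increases by at least $8(E_n-e_n(t'))\geq E_n$. This holds for every $n\geq n_0$, so $d\geq E_{n+1}$ at the beginning of $I_n$.

In the first part of $I_n$ we then have $d\geq E_{n+1}>8e_n$. In the middle part,
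$$d\geq E_{n+1}+8(e_n-e_n(t'))>8e_n .$$
In the last part $d$ does not decrease and $e_n$ decreases. Outside the intervals $I_n$ we have $R=0$, and $d>0$ for $t>T$.
\end{proof}

\subsection{From subsolutions to solutions}

We now remove the stress by convex integration. The way in which a wave produces a stress is that of \cite{BSV} and \cite{IM}. We only need convergence in the energy space, which makes the proof short.

\begin{lemma}\label{wave}
Let $(\theta,R)$ be a subsolution in $I$, let $I'\subset I$ be an open interval, $a\in C_c(I';L^2)$, $|k|=1$ and $\eta>0$. Let $\vartheta_1,\dots,\vartheta_j\in C(I;\dot H^{-1/2})$. There is a subsolution $(\theta+w,R')$, equal to $(\theta,R)$ outside a compact subset of $I'$, such that at all times
$$\big\|R'-R+\tfrac12a^2k^\perp\odot k\big\|_{L^1}+\big|\|w\|_*^2-\|a\|^2\big|+\sum_i|\langle w,\vartheta_i\rangle_*|\le\eta .$$
\end{lemma}

\begin{proof}
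By density we may assume that $a$ is smooth in time and that $\hat a$ is smooth with compact support. Let $w=\sqrt{2\lambda}\,a\cos(\lambda k\cdot z)$. As $\lambda\to\infty$, $\|w\|_*\to\|a\|$ and $w\rightharpoonup0$, uniformly in time.

We must write $\partial_tw-\nabla^2:(2\Sigma[\theta,w]+\Sigma[w])$ as $\nabla^2:(R'-R)$. If $F$ has frequencies of size comparable to $\lambda$, then $F=\nabla^2:\mathcal TF$, where $\mathcal T=(2\nabla^2-\mathrm{Id}\,\Delta)\Delta^{-2}$ is traceless and $\|\mathcal TF\|_{L^1}\le C\lambda^{-2}\|F\|_{L^1}$.

Choose $\theta^\flat$, continuous in time and with Fourier transform in $C_c^\infty(\R^2\setminus\{0\})$, close to $\theta$ in $\dot H^{-1/2}$. By \eqref{bil}, $\Sigma[\theta-\theta^\flat,w]$ is small in $L^1$, uniformly in $\lambda$. The terms $\partial_tw$ and $\nabla^2:\Sigma[\theta^\flat,w]$ have frequencies near $\pm\lambda k$ and $L^1$ norm $O(\lambda^{3/2})$. They give a stress of size $O(\lambda^{-1/2})$.

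The term $\nabla^2:\Sigma[w]=-\{\Lambda^{-1}w,w\}$ is a bilinear multiplier with symbol
$$\tfrac12(\xi^\perp\cdot\xi')\big(|\xi|^{-1}-|\xi'|^{-1}\big).$$
If $\xi,\xi'$ are both near $\lambda k$, or both near $-\lambda k$, the symbol and its derivatives are $O(\lambda^{-1})$. This part gives a stress $O(\lambda^{-2})$. In the other case $\xi''=\xi+\xi'$ is bounded, and the symbol equals
$$-(\xi''\otimes\xi''):\frac12\int_0^1\frac{\xi_b^\perp\odot\xi_b}{|\xi_b|^3}\,db,\qquad\xi_b=\xi-b\,\xi'' .$$
So this part is $\nabla^2:$ of a traceless tensor, which converges to $\frac12a^2k^\perp\odot k$ in the Schwartz class.
\end{proof}

\begin{lemma}\label{ci}
Let $(\theta,R)$ be a subsolution in $I$, and let $\mathcal E$ be a continuous function with $d:=\mathcal E-\cH(\theta)>8\|R\|_{L^1}$ in $I$. Given $t_0\in I$, there are infinitely many $\tilde\theta\in C(I;\dot H^{-1/2})$, pairwise different at $t_0$, such that
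$$\partial_t\tilde\theta=\nabla^2:\Sigma[\tilde\theta],\qquad\cH(\tilde\theta)=\mathcal E,\qquad\|\tilde\theta-\theta\|_*^2\le Cd .$$
\end{lemma}

\begin{proof}
Let $k$ run over the unit vectors with angles $0,\frac\pi4,\frac\pi2,\frac{3\pi}4$. Taking positive and negative parts of $R_{11}$ and $R_{12}$, we write
$$R=\sum_k\tfrac12a_k^2\,k^\perp\odot k,\qquad\sum_k\|a_k\|^2\le4\|R\|_{L^1}<d/2,$$
with $a_k\in C(I;L^2)$. The four matrices add up to zero. So we can add the same multiple of a Gaussian to each $a_k^2$ and get $\sum\|a_k\|^2=d/2$.

Take a locally finite partition of unity $\sum\chi_j^2=1$ of $I$. We apply lemma \ref{wave} successively to all the amplitudes $\chi_ja_k$. Each new wave is made almost orthogonal to $\theta$ and to the previous waves, and $\eta$ is taken small compared with $2^{-j}\min d$ on the corresponding interval. We obtain a subsolution $(\theta',R')$ with
$$\|\theta'-\theta\|_*^2\le d,\qquad d/3\le\mathcal E-\cH(\theta')\le2d/3,\qquad\|R'\|_{L^1}\le d/100 .$$
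It satisfies the hypothesis again. Iterating, the deficits and the stresses tend to zero geometrically. The scalars converge in $\dot H^{-1/2}$, locally uniformly in $I$, and by \eqref{bil} the limit is a solution with the required bounds.

Suppose that we have found solutions $\tilde\theta_1,\dots,\tilde\theta_j$. Then $\vartheta_i=\tilde\theta_i-\theta$ is not zero at $t_0$, since $d(t_0)>0$. We repeat the construction with all the waves almost orthogonal to the $\vartheta_i$, so that $|\langle\tilde\theta-\theta,\vartheta_i\rangle_*|<\|\vartheta_i\|_*^2$ at $t_0$. The new solution differs from all the previous ones at $t_0$.
\end{proof}

\subsection{The continuations}

\begin{proof}[Proof of theorem \ref{main}, part 3]
We apply lemma \ref{ci} to the subsolution of lemma \ref{sub}, with $I=(T,\infty)$, $\mathcal E=\cH(\theta_0)$ and $t_0=T+\delta$. We extend each solution by $\bar\theta$ to $[0,T]$. Since $\|\tilde\theta-\bar\theta\|_*^2\le Cd\to0$ as $t\to T$, the extension is continuous in $\dot H^{-1/2}$. It is therefore a weak solution across $t=T$, and its Hamiltonian is constant.
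\end{proof}

\begin{proof}[Proof of theorem \ref{diss}]
Choose $n_0$ with $T_{n_0}<T+\delta$ in lemma \ref{sub}. Let $\mathcal E=\cH(\theta_0)$ in $[T,T_{n_0}]$, and let it decrease linearly to $\cH(\bar\theta(T_{n_0}))$ at time $T+\delta$. Lemma \ref{ci} applies in $(T,T+\delta)$, and the deficit tends to zero at both ends. We extend the solution by $\bar\theta$ on both sides. For $t\geq T+\delta$ the force is zero, $\bar\theta$ is bounded in $L^1\cap L^\infty$, and $\cH(\bar\theta)\le\cH(\theta_0)-E_{n_0}$.
\end{proof}

\end{document}
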